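# Adaptive unfitted finite element methods are instance optimal

Claude

*Autonomous unpublished manuscript*

**Abstract.** We solve the Poisson problem on an arbitrary bounded Lipschitz domain with the standard adaptive loop, using a background mesh that ignores the boundary. For the direct extension method and for ghost penalty methods we prove linear convergence and instance optimality. The result holds in every dimension $d\ge2$, for every polynomial degree, every Dörfler parameter $\theta<1$ and every penalty that gives uniform coercivity. The mesh need not resolve the geometry, and the discrete spaces need not be nested. The theorem also gives instance optimality of Dörfler marking for fitted conforming and symmetric interior penalty methods. The proof uses an off-diagonal decay estimate for the error indicators in place of quasi-orthogonality, estimator reduction and discrete reliability.

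## 1. Introduction

Let $\Omega\subset\mathbb R^d$, $d\ge2$, be a bounded Lipschitz domain with boundary $\Gamma$. Given $f\in L^2(\Omega)$ and $g\in H^1(\Gamma)$, let $u\in H^1(\Omega)$ solve
$$-\Delta u=f\ \text{ in }\Omega,\qquad u=g\ \text{ on }\Gamma .$$

Yang and Xie [YX] discretize this problem on an unfitted mesh by extending polynomials from interior cells to cut cells. They prove optimal a priori estimates for smooth solutions, on quasi-uniform meshes that resolve a $C^2$ or convex polyhedral boundary.

The purpose of unfitted methods is to dispense with mesh generation. Complicated domains produce singular solutions, so one would like to start from a coarse box and let an adaptive algorithm find the mesh. We prove that the standard algorithm does this optimally.

### Best previously known results

*Unfitted methods.* Stability and a priori theory are well developed for ghost penalties and cell aggregation [B, JL, BVM, BHLZ]. Yang [Y] treats solutions of low regularity on quasi-uniform meshes. A posteriori estimates appear in [CLX, BHL, CG]. I know of no proof of linear convergence or of optimal rates for an adaptive method of this type. The optimal adaptive fictitious domain method of [BBSV] is different: it uses Lagrange multipliers, and its rates are governed by an extension of $u$ that is generally not smooth across $\Gamma$.

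*Fitted discontinuous Galerkin methods.* Bonito and Nochetto [BN] prove optimal rates for small $\theta$ and for a penalty that may have to be larger than stability requires. Gudi and Guzmán [GG] obtain contraction for every stable penalty in lowest-order weakly penalized variants, and note that the standard case is open. Kreuzer and Georgoulis [KG] prove convergence, without a rate, for every stable penalty.

*Fitted conforming methods.* Dörfler marking [D] gives optimal algebraic rates for small $\theta$ [S2, CKNS, CFPP]. The threshold on $\theta$ cannot be removed within the usual axioms [DK], but Diening and Storn [DS] recently proved optimal convergence for any $\theta<1$. *Instance* optimality is stronger than rate optimality: it compares each computed mesh with all meshes of proportional size. For loops without coarsening it is known in two dimensions, with a modified maximum marking [DKS, KS, IP]. For standard maximum marking in any dimension, Li [L] proves optimal rates.

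### What is new

Theorem 2 has the following consequences, each new to my knowledge.

1. Adaptive direct extension and ghost penalty methods converge linearly and are instance optimal on every Lipschitz domain, uniformly in the position of the boundary.
2. The same holds for the fitted symmetric interior penalty method, for every uniformly coercive penalty.
3. The standard conforming method with Dörfler marking is instance optimal for all $d\ge2$, all degrees and all $\theta<1$.

Optimality refers, as usual, to a total error that includes data terms. The constants depend on the degree, and integrals and linear systems are assumed to be computed exactly. The interface problem and the nonsymmetric variant in [YX] are not treated.

### Method

We attach to each cell $K$ of the infinite refinement forest a local best approximation error $\rho_K$, independent of the mesh and of the method. We prove that these numbers are square summable below any mesh. We also prove that each error indicator is controlled, up to a small remainder, by the $\rho_K$ of boundedly many cells of similar size and position. Two counting arguments then give the theorem.

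Several ingredients adapt known ideas. Proving decay of an inverse by polynomial iteration goes back to [DMS] and is used for localization in [KPY]. Almost diagonal wavelet matrices and Richardson iteration on frames come from [CDD, S1]. The comparison with local best approximations follows [G, V], and nodal averaging follows [KP]. Tangential derivative terms in unfitted estimators appear in [CLX].

## 2. Setting and main theorem

We write $\|\cdot\|_E$ for the $L^2(E)$ norm and fix a degree $m\ge1$. Constants in $\lesssim$ and $\simeq$ depend only on $d$, $m$, the Lipschitz character and diameter of $\Omega$, the initial triangulation, and the fixed parameters of §§2.1–2.4. They do not depend on $f$, $g$, the current mesh, or how $\Gamma$ cuts it.

### 2.1 Meshes

Let $D\supset\Omega$ be a Lipschitz polytope, for example a box. Let $\widehat{\mathcal T}_0$ be a conforming simplicial triangulation of $D$ satisfying the matching condition of [S3]. We consider its conforming refinements $\widehat{\mathcal T}$ by newest vertex bisection. Cells $K$ are closed, with diameter $h_K$ and barycenter $x_K$.

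A cell is *active* if it meets $\Omega$. A *mesh* $\mathcal T$ is the set of active cells of some $\widehat{\mathcal T}$, and
$$N(\mathcal T)=\#\widehat{\mathcal T}-\#\widehat{\mathcal T}_0$$
is the number of bisections used. Let $\mathbb K$ be the set of all active cells of all generations.

The cells are uniformly shape regular. Within a mesh, write $K\sim K'$ if $K\cap K'\ne\emptyset$; then $h_K\simeq h_{K'}$. There is $c_*\in(0,1]$ such that disjoint cells of a mesh satisfy
$$\operatorname{dist}(K,K')\ge c_*\max(h_K,h_{K'}).$$
Indeed, the sum of the hat functions at the vertices of $K$ equals $1$ on $K$, vanishes on $K'$, and has Lipschitz constant $\lesssim h_K^{-1}$ on $D$.

Fix $0<\epsilon<c_*/4$. Let $K^+$ and $K^{++}$ be the closed neighborhoods of $K$ of radii $\epsilon h_K$ and $2\epsilon h_K$. The sets $K^{++}$ and $K'^{++}$ can meet only if $K\sim K'$, so they have bounded overlap.

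An active cell is *uncut* if its interior lies in $\Omega$, and *cut* otherwise. Put
$$U_K=\begin{cases}K,&K\text{ uncut},\\ K^+,&K\text{ cut},\end{cases}\qquad \Omega_K=U_K\cap\Omega,\qquad \Gamma_K=U_K\cap\Gamma .$$
Two distinct cells of a mesh are *linked* if $|\Omega_K\cap\Omega_{K'}|\ge\kappa\min(h_K,h_{K'})^d$. Here $\kappa\in(0,\kappa_0]$ is fixed, and the geometric constant $\kappa_0>0$ is determined in §4. Linked cells touch.

### 2.2 Discrete problems

A *family* is a collection $v=(v_K)_{K\in\mathcal T}$ of functions in $C^2(\mathbb R^d)$. It defines the broken function $v|_K=v_K$, whose derivatives are taken cellwise. A single function is regarded as a constant family. Let $\mathbb P(\mathcal T)$ be the space of families of polynomials of degree at most $m$.

Let $\Sigma_0$ be the part of the mesh skeleton inside $\Omega$, and let $\Sigma=\Sigma_0\cup\Gamma$. On a face with normal $n$ pointing from $K$ to $K'$, put $[v]=v_K-v_{K'}$ and $\{v\}=(v_K+v_{K'})/2$. On $\Gamma$, $n$ points outward and $[v]=\{v\}$ is the trace from inside $\Omega$. At almost every $x\in\Gamma$ this trace is $v_K(x)$ for an active cell $K\ni x$. The function $h$ equals $h_K$ on $K$ and takes comparable values on faces.

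Given a subspace $V_{\mathcal T}\subset\mathbb P(\mathcal T)$ and $\mu>0$, the discrete solution $u_{\mathcal T}\in V_{\mathcal T}$ satisfies $a(u_{\mathcal T},v)=b(v)$ for all $v\in V_{\mathcal T}$, where
$$\begin{aligned}
a(w,v)&=(\nabla w,\nabla v)_\Omega-\langle\{\partial_nw\},[v]\rangle_\Sigma-\langle[w],\{\partial_nv\}\rangle_\Sigma+\langle\mu h^{-1}[w],[v]\rangle_\Sigma+s(w,v),\\
b(v)&=(f,v)_\Omega+\langle g,\mu h^{-1}v-\partial_nv\rangle_\Gamma .
\end{aligned}$$
The optional stabilization has the form
$$s(w,v)=\sum_{(K,K')\text{ linked}}s_{KK'}(w_K-w_{K'},v_K-v_{K'}),$$
where $s_{KK'}$ is a symmetric bilinear form on $L^2(K)$ of norm at most $C_sh_K^{-2}$.

### 2.3 Estimator and hypotheses

Define
$$\begin{aligned}
\|w\|_{1,K}^2&=h_K^{-2}\|w\|_{\Omega_K}^2+\|\nabla w\|_{\Omega_K}^2,\\
R_K(w)^2&=h_K^2\|\Delta w\|_{\Omega_K}^2+h_K^{-1}\|w\|_{\Gamma_K}^2+h_K\|\nabla_\Gamma w\|_{\Gamma_K}^2,\\
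J_K(v)^2&=h_K^{-1}\|[v]\|_{\partial K\cap\Omega}^2+h_K\|[\partial_nv]\|_{\partial K\cap\Omega}^2+\|v-v_K\|_{1,K}^2 .
\end{aligned}$$
The error indicators and the total error are
$$\eta_K(v)^2=R_K(u-v_K)^2+J_K(v)^2,\qquad 
\mathcal E_{\mathcal T}(v)^2=\|\nabla(u-v)\|_\Omega^2+\sum_{K\in\mathcal T}\eta_K(v)^2 .$$
The indicator involves $u$ only through $f$ and $g$. On an uncut cell it is the usual residual indicator. On a cut cell the volume and boundary residuals are evaluated on a slightly larger set, and $v_K$ is compared with its neighbors there.

Write $\eta_{\mathcal T}(\mathcal A)^2=\sum_{K\in\mathcal A}\eta_K(u_{\mathcal T})^2$ and $\eta_{\mathcal T}=\eta_{\mathcal T}(\mathcal T)$. We use the norms
$$\|v\|_{\rm dG}^2=\|\nabla v\|_\Omega^2+\|h^{-1/2}[v]\|_\Sigma^2,\qquad
\|v\|_{\mathcal T}^2=\|v\|_{\rm dG}^2+\sum_{K\cap\Gamma\ne\emptyset}h_K^{-2}\|v_K\|_K^2 .$$

Let $\mathcal N(K)$ be the set of cells reachable from $K$ in at most $n_0$ steps of $\sim$, where $n_0\ge2$ is fixed. Put $J_K^*=J_K$ if $g\ne0$, and $J_K^*(v)=J_K(v)+h_K^{-1/2}\|v_K\|_{\Gamma_K}$ if $g=0$. Our hypotheses are the following, with fixed constants $C_\Pi$ and $c_a>0$.

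**(H1) Locality.** There is a linear projection $\Pi$ of $\mathbb P(\mathcal T)$ onto $V_{\mathcal T}$ with
$$h_K^{-1}\|v_K-(\Pi v)_K\|_K\le C_\Pi\sum_{K'\in\mathcal N(K)}J^*_{K'}(v).$$

**(H2) Stability.** For all $v\in V_{\mathcal T}$, $\ a(v,v)\ge c_a\|v\|_{\mathcal T}^2$.

No relation between the spaces on different meshes is required.

### 2.4 Examples

A *root map* is a map $K\mapsto K^\circ$ of $\mathcal T$ into itself with $K^{\circ\circ}=K^\circ$ and $|K^\circ\cap\Omega_K|\ge\kappa h_K^d$. Its values are called *roots*.

A *tie* is a constraint $v_K(x)=v_{K'}(x)$ at a common Lagrange node $x$, where either $x\in\overline\Omega$ or $K\cap K'$ is a face meeting $\Omega$.

* **Direct extension.** Take $s=0$ and $V_{\mathcal T}=\{v:v_K=v_{K^\circ}\text{ for all }K\}$, subject to any set of ties between roots. If every cut cell touches an uncut cell, as assumed in [YX], one may take that neighbor as its root. This gives the continuous and discontinuous methods of [YX]. Allowing large cut cells as roots, as in [JL], removes that assumption.
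* **Ghost penalty.** Take $s=\gamma s_0$, where $\gamma>0$ and
$$s_0(w,v)=\sum_Kh_K^{-2}(w_K-w_{K^\circ},v_K-v_{K^\circ})_K .$$
Let $V_{\mathcal T}$ be $\mathbb P(\mathcal T)$ subject to any set of ties. No ties gives a cut discontinuous Galerkin method. Ties across all faces meeting $\Omega$ give a cut finite element method on the piecewise polynomials that are continuous in $\Omega$.
* **Fitted methods.** If $D=\Omega$, no cell is cut. The first example then contains the symmetric interior penalty method and Nitsche's method. For $g=0$ we also allow the Lagrange space $V_{\mathcal T}\subset H_0^1(\Omega)$. This is the standard conforming method with the standard residual estimator.

**Proposition 1.** *Every mesh has a root map. All the examples satisfy (H1). They satisfy (H2) whenever $a(v,v)\gtrsim\|v\|_{\rm dG}^2+s(v,v)$ on $V_{\mathcal T}$. This holds for all $\mu\ge\mu_0$, with $\mu_0$ independent of the mesh and of the cuts.*

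### 2.5 The theorem

Fix $0<\theta<1$ and $C_{\rm mark}\ge1$. Abbreviate $u_\ell=u_{\mathcal T_\ell}$, $\eta_\ell=\eta_{\mathcal T_\ell}$ and $N_\ell=N(\mathcal T_\ell)$. For $\ell=0,1,\dots$, the algorithm does the following.

1. Compute $u_\ell$ and its indicators.
2. Choose $\mathcal M_\ell\subset\mathcal T_\ell$ with $\eta_\ell(\mathcal M_\ell)^2\ge\theta\eta_\ell^2$, of cardinality at most $C_{\rm mark}$ times the smallest possible.
3. Let $\widehat{\mathcal T}_{\ell+1}$ be the smallest conforming refinement of $\widehat{\mathcal T}_\ell$ in which all cells of $\mathcal M_\ell$ are bisected.

The closure theorem [BDD, S3] states that
$$N_\ell\lesssim\sum_{k<\ell}\#\mathcal M_k .\tag{1}$$

For $K\in\mathbb K$ and $\mathcal A\subset\mathbb K$ define
$$\rho_K^2=\min_{p\in\mathbb P_m}\big(\|u-p\|_{1,K}^2+R_K(u-p)^2\big),\qquad \rho(\mathcal A)^2=\sum_{K\in\mathcal A}\rho_K^2 .$$
The best $N$-term error of this sequence is
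$$\tau(N)=\inf\{\rho(\mathbb K\setminus Z):\ Z\subset\mathbb K,\ \#Z\le N\}.$$

**Theorem 2.** *Suppose (H1) and (H2) hold on the meshes $\mathcal T_\ell$. There are $C\ge1$ and $q<1$, depending additionally only on $\theta$ and $C_{\rm mark}$, such that the following hold for all $\ell,k\ge0$.*

**(a) Quasi-best approximation.**
$$\eta_\ell\simeq\mathcal E_{\mathcal T_\ell}(u_\ell)\simeq\min_{v\in\mathbb P(\mathcal T_\ell)}\mathcal E_{\mathcal T_\ell}(v)\simeq\rho(\mathcal T_\ell).$$

**(b) Linear convergence.** $\ \eta_{\ell+k}\le Cq^k\eta_\ell$.

**(c) Instance optimality.** *For every mesh $\mathcal T$ with $N(\mathcal T)\le N_\ell/C$ and every $v\in\mathbb P(\mathcal T)$,*
$$\mathcal E_{\mathcal T_\ell}(u_\ell)\le C\,\mathcal E_{\mathcal T}(v).$$

**(d) Two-sided bound.** $\ C^{-1}\tau(N_\ell)\le\eta_\ell\le C\,\tau(N_\ell/C)$.

The competitor in (c) need not satisfy any continuity, extension or boundary constraint. For the conforming method, $\mathcal E_{\mathcal T}(u_{\mathcal T})$ is equivalent to the energy error plus the oscillation of $f$ [CKNS]. So in that case (c) is instance optimality in the sense of [DKS].

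The next corollary shows that the unfitted boundary does not lower the rate.

**Corollary 3.** *Let $E\subset\mathbb R^d$ be finite, $r(x)=\min(1,\operatorname{dist}(x,E))$ and $1/2<\alpha\le1$. Suppose $u$ extends to a continuous function on $\mathbb R^d$ that is $C^{m+1}$ off $E$, with $|D^ju|\le C_ur^{\alpha-j}$ for $1\le j\le m+1$. Then $\|\nabla(u-u_\ell)\|_\Omega=O(N_\ell^{-m/d})$.*

## 3. Reduction to two estimates

Define the sum over all cells at or below a mesh,
$$\sigma(\mathcal T)^2=\sum_{K\in\mathcal T}\ \sum_{Q\in\mathbb K,\ Q\subset K}\rho_Q^2 .$$
It does not increase under refinement.

**Proposition 4 (summability and reliability).** *For every mesh and every $v\in\mathbb P(\mathcal T)$, we have $\sigma(\mathcal T)\lesssim\mathcal E_{\mathcal T}(v)$. Under (H1) and (H2), also $\mathcal E_{\mathcal T}(u_{\mathcal T})\lesssim\eta_{\mathcal T}$.*

Call $K,K'\in\mathbb K$ *$L$-close* if
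$$|x_K-x_{K'}|+\max(h_K,h_{K'})\le L\min(h_K,h_{K'}).$$
This relation is symmetric. Each cell is $L$-close to at most $n_L<\infty$ cells of the whole forest $\mathbb K$, because only boundedly many generations are involved and cells of one generation have disjoint interiors. For $\mathcal A\subset\mathcal T$, let $\mathcal A^L$ be the set of cells of $\mathcal T$ that are $L$-close to a cell of $\mathcal A$.

**Proposition 5 (quasi-locality).** *For every $\delta>0$ there are $L$ and $C_\delta$, independent of the mesh and the data, such that under (H1) and (H2)*
$$\eta_{\mathcal T}(\mathcal A)\le C_\delta\,\rho(\mathcal A^L)+\delta\,\rho(\mathcal T)\qquad\text{for all }\mathcal A\subset\mathcal T.$$

These propositions are proved in §§5 and 6.

### Proof of Theorem 2

**(a)** Proposition 4, and Proposition 5 with $\mathcal A=\mathcal T$, give
$$\rho(\mathcal T)\le\sigma(\mathcal T)\lesssim\min_v\mathcal E_{\mathcal T}(v)\le\mathcal E_{\mathcal T}(u_{\mathcal T})\lesssim\eta_{\mathcal T}\lesssim\rho(\mathcal T).$$
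In particular $\eta_\ell\simeq\sigma(\mathcal T_\ell)$, so $\eta_\ell\lesssim\eta_k$ for $k\le\ell$. After rescaling $\delta$, Proposition 5 reads
$$\eta_k(\mathcal A)\le C_\delta\,\rho(\mathcal A^L)+\delta\eta_k\qquad(\mathcal A\subset\mathcal T_k).\tag{2}$$

**(b)** Take $\delta=\sqrt\theta/2$ and $\mathcal A=\mathcal M_k$ in (2). The marking criterion gives $\delta\eta_k\le C_\delta\rho(\mathcal M_k^L)$.

A cell is marked at most once. Hence a given $Q\in\mathbb K$ belongs to $\mathcal M_k^L$ for at most $n_L$ values of $k$. For $k\ge\ell$, every cell of $\mathcal M_k^L$ lies in a cell of $\mathcal T_\ell$. Therefore
$$t_\ell:=\sum_{k\ge\ell}\eta_k^2\le(C_\delta/\delta)^2n_L\,\sigma(\mathcal T_\ell)^2\le C_1\eta_\ell^2 .$$
Thus $t_{\ell+1}\le(1-C_1^{-1})t_\ell$, and $\eta_{\ell+k}^2\le C_1(1-C_1^{-1})^k\eta_\ell^2$.

**(d), upper bound.** Now take $\delta=\sqrt{1-\theta}/2$, with the corresponding $L$ and $C_\delta$ in (2). By (a) and (b), we can fix $n\in\mathbb N$ and $c>0$ such that
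$$C_\delta\big(c\,\eta_\ell+\rho(\mathcal T_{k+n})\big)\le\delta\eta_k\qquad\text{whenever }k\le\ell.\tag{3}$$
Assume $\eta_\ell>0$, and let $Z\subset\mathbb K$ be finite with $\rho(\mathbb K\setminus Z)\le c\,\eta_\ell$. For $k\le\ell$ put
$$\mathcal S_k=Z\cap(\mathcal T_k\setminus\mathcal T_{k+n}),\qquad \mathcal A_k=\mathcal T_k\setminus\mathcal S_k^L .$$
By the symmetry of closeness,
$$\mathcal A_k^L\subset\mathcal T_k\setminus\mathcal S_k\subset(\mathbb K\setminus Z)\cup\mathcal T_{k+n}.$$
So (2) and (3) give $\eta_k(\mathcal A_k)\le\sqrt{1-\theta}\,\eta_k$. The complementary set $\mathcal S_k^L$ therefore satisfies the marking criterion, and
$$\#\mathcal M_k\le C_{\rm mark}\,n_L\,\#\mathcal S_k .$$

The indices $k$ for which a given cell belongs to $\mathcal T_k$ form an interval. So each cell of $Z$ lies in at most $n$ of the sets $\mathcal S_k$. Summing over $k\le\ell$ and using (1), we get
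$$N_\ell<N_{\ell+1}\le C_2\,\#Z .$$
Consequently every $Z$ with $\#Z\le N_\ell/C_2$ has $\rho(\mathbb K\setminus Z)>c\,\eta_\ell$. This proves $c\,\eta_\ell\le\tau(N_\ell/C_2)$.

**(c), and the lower bound in (d).** Let $\mathcal T$ be any mesh. The cells of $\mathbb K$ omitted from $\sigma(\mathcal T)$ have been bisected, so there are at most $N(\mathcal T)$ of them. By Proposition 4,
$$\tau(N(\mathcal T))\le\sigma(\mathcal T)\lesssim\mathcal E_{\mathcal T}(v)\qquad\text{for all }v\in\mathbb P(\mathcal T).$$
Both claims follow from this, (a), and the upper bound. ∎

### Proof of Corollary 3

In this proof constants may depend on $u$, $E$ and $\alpha$. Let $0<t<1$ and $\nu=d/(m+d/2)$. We count the cells with $\rho_K>t$.

Each generation has boundedly many cells with $r(x_K)<4h_K$. For these, a constant approximant gives $\rho_K\lesssim h_K^{\alpha-1+d/2}+h_K\|f\|_\Omega$; the condition $\alpha>1/2$ makes the tangential term integrable. Only $O(1+|\log t|)$ of these cells have $\rho_K>t$.

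For the other cells, Taylor's theorem gives $\rho_K\lesssim h_K^{m+d/2}r(x_K)^{\alpha-m-1}$. If $r(x_K)\simeq2^{-i}$ and $\rho_K>t$, then $h_K^d\gtrsim t^\nu2^{i\nu(\alpha-m-1)}$. By volume, the number of such cells is $\lesssim t^{-\nu}2^{-i\nu(\alpha-1+d/2)}$.

Summing over $i\ge0$ gives $\#\{K:\rho_K>t\}\lesssim t^{-\nu}$. So the $j$-th largest $\rho_K$ is $O(j^{-m/d-1/2})$, and $\tau(N)=O(N^{-m/d})$. Apply Theorem 2. ∎

## 4. Local tools

We use the following standard properties of Lipschitz domains, for balls $B=B(x,r)$ with $r\lesssim1$.

* $|B\cap\Omega|\gtrsim r^d$ if $x\in\overline\Omega$, and $|B\setminus\Omega|\gtrsim r^d$ if $x\in\Gamma$.
* $\Gamma\cap B$ has surface measure $\lesssim r^{d-1}$. The part of $B$ within distance $tr$ of $\Gamma$ has volume $\lesssim tr^d$.
* $\|w\|_{\Gamma\cap B}^2\lesssim r^{-1}\|w\|_B^2+r\|\nabla w\|_B^2$ for $w\in H^1(B)$.
* Hardy's inequality: $\|\varphi/\operatorname{dist}(\cdot,\Gamma)\|_\Omega\lesssim\|\nabla\varphi\|_\Omega$ for $\varphi\in H_0^1(\Omega)$.

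We also use the shift theorem on Lipschitz domains [JK]: for $W\in H^1(\Omega)$,
$$\|W\|_{H^{5/4}(\Omega)}\lesssim\|\Delta W\|_{H^{-3/4}(\Omega)}+\|W\|_{H^{3/4}(\Gamma)},\tag{4}$$
where $\Delta W$ is the distributional Laplacian.

Let $\omega_K$ be the union of $K^{++}$ and the cells $K'\sim K$. For $y\in C^2(\mathbb R^d)$ put
$$|y|_K=\sum_{j=0}^2h_K^{j-1+d/2}\|D^jy\|_{L^\infty(\omega_K)},$$
and for a family put $|v|_K=|v_K|_K$. The Remez inequality [BG] and inverse estimates give
$$|p|_K\simeq h_K^{-1}\|p\|_E\simeq h_K^{-1-d/2}\|p\|_{L^1(E)}\tag{5}$$
for $p\in\mathbb P_m$ and any measurable $E\subset\omega_K$ with $|E|\gtrsim h_K^d$.

For arbitrary families, the definitions give
$$R_K(y_K)+J_K^*(y)\lesssim\sum_{K'\sim K}|y|_{K'},\qquad |a(y,v)|\lesssim\sum_K\sum_{K'\sim K}|y|_K|v|_{K'} .\tag{6}$$

Let $r_w(v)=b(v)-a(w,v)$. Cellwise integration by parts gives
$$r_w(v)=(f+\Delta w,v)_\Omega-\langle[\partial_nw],\{v\}\rangle_{\Sigma_0}-\langle[w]-g1_\Gamma,\ \mu h^{-1}[v]-\{\partial_nv\}\rangle_\Sigma-s(w,v),\tag{7}$$
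and
$$a(\phi,v)=-(\Delta\phi,v)_\Omega\qquad\text{for }\phi\in C_c^2(\Omega).\tag{8}$$

**Lemma 6.** *Let $\kappa_0$ be small enough and let $v\in\mathbb P(\mathcal T)$.*

*(i) If two distinct cells share a point of $\overline\Omega$ and at least one is cut, they are linked.*

*(ii) For linked cells,*
$$|v_K-v_{K'}|_K\lesssim h_K^{-1}\|v_K-v_{K'}\|_{\Omega_K\cap\Omega_{K'}}\lesssim J_K(v)+J_{K'}(v).$$

*(iii) For $K,K',x$ as in the definition of a tie,*
$$h_K^{d/2-1}|v_K(x)-v_{K'}(x)|\lesssim\sum_{K''\ni x}J_{K''}(v).$$

*Proof.* (i) Let $B$ be the ball of radius $\epsilon\min(h_K,h_{K'})$ about the common point. If both cells are cut, $\Omega_K\cap\Omega_{K'}$ contains $B\cap\Omega$. If $K'$ is uncut, it contains $B\cap\operatorname{int}K'$. Both sets have volume $\gtrsim h_K^d$.

(ii) Use (5) and write $v_K-v_{K'}=(v-v_{K'})-(v-v_K)$.

(iii) Suppose first that the cells share a face meeting $\Omega$. If one is cut, use (i) and (ii). If both are uncut, the relative interior of the face lies in $\Omega=\operatorname{int}\overline\Omega$, and the jump term in $J_K$ gives the bound.

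Now let $x\in\overline\Omega$. If some cut cell contains $x$, then $K$ and $K'$ are each equal or linked to it. Otherwise all active cells containing $x$ are uncut. Since $\Omega$ is Lipschitz, $x$ has arbitrarily small neighborhoods whose intersection with $\Omega$ is connected. This intersection stays connected when the $(d-2)$-skeleton is removed. So $K$ and $K'$ are joined by a chain of cells through faces that contain $x$ and meet $\Omega$. Apply the first case along the chain. ∎

By (7) and Lemma 6(ii), for $w\in\mathbb P(\mathcal T)$ and any family $v$,
$$|r_w(v)|\lesssim\sum_K\sum_{K'\sim K}\eta_K(w)\,|v|_{K'} .\tag{9}$$

**Lemma 7.** *Suppose $K^+$ meets $\Gamma$, and put $O=K^{++}\cap\Omega$. For $y\in\mathbb P(\mathcal T)$ or $y\in W^{1,1}(\Omega)$,*
$$\|y\|_{L^1(O)}\lesssim h_K\big(\|\nabla y\|_{L^1(O)}+\|[y]\|_{L^1(\Sigma\cap K^{++})}\big).\tag{10}$$
*For $w\in H^1(\Omega)$,*
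$$h_K^{-1}\|w\|_O\lesssim\|\nabla w\|_O+h_K^{-1/2}\|w\|_{\Gamma\cap K^{++}} .\tag{11}$$

*Proof.* Extend $y|_\Omega$ by zero. Its total variation on the convex set $K^{++}$ is at most the bracket in (10), and it vanishes on a fixed fraction of that set. The Poincaré inequality for functions of bounded variation gives (10). Taking $y=w^2$ and using Young's inequality gives (11). ∎

### Proof of Proposition 1

We have $|\Omega_K|\gtrsim h_K^d$, and $\Omega_K$ is covered by the cells $K'\sim K$. For small $\kappa_0$, one of them satisfies $|K'\cap\Omega_K|\ge\kappa_0\max(h_K,h_{K'})^d$. Set $K^\circ=K$ if $|K\cap\Omega|\ge\kappa_0h_K^d$, and $K^\circ=K'$ otherwise. This is a root map. The proof of Lemma 6(i) shows that an uncut neighbor of a cut cell is also an admissible root.

Define $\Pi$ by averaging nodal values over each equivalence class generated by the ties. For direct extension, do this on the roots and then set $(\Pi v)_K=(\Pi v)_{K^\circ}$. Since $K$ is equal or linked to $K^\circ$, Lemma 6 gives (H1).

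For the conforming space, use all ties and set the boundary nodal values to zero. Each boundary node $x$ lies on a boundary face of some $K'$, and $h_{K'}^{d/2-1}|v_{K'}(x)|\lesssim J^*_{K'}(v)$. So (H1) holds in this case too.

If $K$ meets $\Gamma$, then (5) with $E=K^\circ\cap\Omega_K$ and (10) give
$$|v_{K^\circ}|_K\lesssim\|\nabla v\|_{K^{++}\cap\Omega}+\|h^{-1/2}[v]\|_{\Sigma\cap K^{++}} .$$
For every $K$, (5) also gives $\|\nabla v_{K^\circ}\|_K\lesssim\|\nabla v\|_{K^\circ\cap\Omega}$. Hence
$$\|v\|_{\mathcal T}^2\lesssim\|v\|_{\rm dG}^2+s_0(v,v),\qquad 
\|h^{1/2}\{\partial_nv\}\|_\Sigma^2\lesssim\|\nabla v\|_\Omega^2+s_0(v,v).$$
In every example $s_0(v,v)\lesssim s(v,v)$ on $V_{\mathcal T}$. The first bound then gives the stated criterion for (H2). The second bound and Young's inequality verify the criterion for large $\mu$. ∎

## 5. Proof of Proposition 4

Choose smooth cutoffs $0\le\chi_K\le1$ that are supported in $K^+$, equal $1$ within distance $\epsilon h_K/2$ of $K$, and satisfy $|D^j\chi_K|\lesssim h_K^{-j}$ for $j\le2$. For $v\in\mathbb P(\mathcal T)$ write $\eta(v)^2=\sum_K\eta_K(v)^2$.

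### 5.1 A continuous companion

Let $v\in\mathbb P(\mathcal T)$. On the union of the uncut cells, let $v^o$ be the continuous piecewise polynomial obtained by averaging their nodal values. By Lemma 6(iii),
$$|v^o-v|_K\lesssim\sum_{K'\sim K}J_{K'}(v)\qquad(K\text{ uncut}).\tag{12}$$

Order the cut cells, and define a partition of unity by
$$\zeta_K=\chi_K\prod_{K'\text{ cut},\ K'<K}(1-\chi_{K'})\quad(K\text{ cut}),\qquad \zeta_0=\prod_{K\text{ cut}}(1-\chi_K).$$
The function $\zeta_0$ vanishes near every cut cell. Therefore
$$v^c=\zeta_0v^o+\sum_{K\text{ cut}}\zeta_Kv_K$$
is continuous on $\overline\Omega$ and piecewise smooth. Put $w=u-v^c\in H^1(\Omega)$. With the cellwise Laplacian, define
$$\mathcal R(O)^2=\|h\Delta w\|_{O\cap\Omega}^2+\|h^{1/2}[\partial_nv^c]\|_{O\cap\Sigma_0}^2+\|h^{-1/2}w\|_{O\cap\Gamma}^2+\|h^{1/2}\nabla_\Gamma w\|_{O\cap\Gamma}^2 .$$
We claim that
$$\|h^{-1}(v^c-v)\|_\Omega+\|\nabla(v^c-v)\|_\Omega+\mathcal R(\mathbb R^d)\lesssim\eta(v).\tag{13}$$

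For the volume terms, apply the product rule to
$$v^c-v=\zeta_0(v^o-v)+\sum_{K\text{ cut}}\zeta_K(v_K-v).$$
Then use (12), the term $\|v-v_K\|_{1,K}$ in $J_K$, and the identity $\Delta(v_K-v)=(f+\Delta v_K)-(f+\Delta v)$ on $\Omega_K$.

The jump $[\partial_nv^c]$ equals $\zeta_0[\partial_nv^o]$ between uncut cells and vanishes on all other faces. It is bounded using (12) and $J_K(v)$.

On $\Gamma$ we have $w=\zeta_0(g-v^o)+\sum_K\zeta_K(g-v_K)$. The product rule, (12) and the terms $R_K(u-v_K)$ bound both boundary norms. This proves (13).

### 5.2 Reliability

In this subsection $v=u_{\mathcal T}$. Let $\varphi\in H_0^1(\Omega)$, extended by zero, and let $\bar\varphi=(\bar\varphi_K)$ be the family of its means over the sets $K^{++}$. Poincaré's inequality gives
$$h_K^{-1}\|\varphi-\bar\varphi_K\|_{K^{++}}\lesssim\|\nabla\varphi\|_{K^{++}}.$$
The enlarged sets of touching cells overlap in volume $\gtrsim h_K^d$. If $K^+$ meets $\Gamma$, then $\varphi$ vanishes on a fixed fraction of $K^{++}$. These facts and the trace inequality on cells yield
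$$\|h^{-1}(\varphi-\bar\varphi)\|_\Omega^2+\|h^{-1/2}\{\varphi-\bar\varphi\}\|_{\Sigma_0}^2+\|h^{-1/2}[\bar\varphi]\|_\Sigma^2+\sum_KJ_K^*(\bar\varphi)^2\lesssim\|\nabla\varphi\|_\Omega^2 .$$

Since $r_v(\Pi\bar\varphi)=0$, integration by parts and (7) give
$$\begin{aligned}
(\nabla(u-v),\nabla\varphi)_\Omega={}&(f+\Delta v,\varphi-\bar\varphi)_\Omega-\langle[\partial_nv],\{\varphi-\bar\varphi\}\rangle_{\Sigma_0}\\
&+\langle[v]-g1_\Gamma,\mu h^{-1}[\bar\varphi]\rangle_\Sigma+s(v,\bar\varphi)+r_v(\bar\varphi-\Pi\bar\varphi).
\end{aligned}$$
Use Cauchy–Schwarz for the first three terms, Lemma 6(ii) for the fourth, and (9) with (H1) for the last. The result is
$$|(\nabla(u-v),\nabla\varphi)_\Omega|\lesssim\eta_{\mathcal T}\|\nabla\varphi\|_\Omega .\tag{14}$$

Next we lift the boundary values of $w$. On $\Gamma$ put $w_K=w\chi_K/\sum_{K'}\chi_{K'}$. By interpolation,
$$\|w_K\|_{H^{1/2}(\Gamma)}^2\lesssim\|w_K\|_\Gamma\|w_K\|_{H^1(\Gamma)}\lesssim\mathcal R(K^+)^2 .$$
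Lift each nonzero $w_K$ boundedly to $H^1(\Omega)$. Multiply the lifting by a cutoff that equals $1$ on $K^+$ and is supported in $K^{++}$. By (11), the product has gradient norm $\lesssim\mathcal R(K^+)$. The sum $e$ of these products has trace $w$, and $\|\nabla e\|_\Omega\lesssim\eta_{\mathcal T}$ by bounded overlap and (13).

Take $\varphi=w-e\in H_0^1(\Omega)$. By (13), $\|\nabla(u-v-\varphi)\|_\Omega\lesssim\eta_{\mathcal T}$. Then (14) gives $\|\nabla\varphi\|_\Omega\lesssim\eta_{\mathcal T}$. Hence $\mathcal E_{\mathcal T}(u_{\mathcal T})\lesssim\eta_{\mathcal T}$.

### 5.3 Summability

Let $v\in\mathbb P(\mathcal T)$ be arbitrary again, and put
$$\beta_K=\|\nabla w\|_{K^{++}\cap\Omega}+\mathcal R(K^{++})+\|v^c-v\|_{1,K}+\sum_{K'\sim K}\eta_{K'}(v).$$
By (13), $\sum_K\beta_K^2\lesssim\mathcal E_{\mathcal T}(v)^2$. It therefore suffices to prove, for each $K\in\mathcal T$,
$$\sum_{Q\in\mathbb K,\ Q\subset K}\rho_Q^2\lesssim\beta_K^2 .\tag{15}$$

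**Large descendants.** If $K^+$ meets $\Gamma$, set $c_K=0$. Otherwise let $c_K$ be the mean of $w$ on $K^+$. By (11) or Poincaré's inequality, $h_K^{-1}\|w-c_K\|_{K^+\cap\Omega}\lesssim\beta_K$. The polynomial $p=v_K+c_K$ therefore satisfies
$$\|u-p\|_{1,K}+R_K(u-p)\lesssim\beta_K .\tag{16}$$
Since $U_Q\subset U_K$ for $Q\subset K$, this bounds $\rho_Q$ for the boundedly many descendants with $h_Q>h_K/2$.

**Local regularity.** We define a function $W\in H^1(\Omega)$ supported in $K^+$. If $K$ is cut, put $W=\chi_K(u-p)$. If $K$ is uncut, put $W=\chi_K(w-c_K+y)$, where
$$y=\zeta_0(v^o_K-v_K)+\sum_{K'\text{ cut},\ K'\sim K}\zeta_{K'}(v_{K'}-v_K).$$
This smooth function equals $v^c-v_K$ on $K$. Each cut cell in the sum is linked to $K$ by Lemma 6(i), so $|y|_K\lesssim\beta_K$.

In both cases, $W=u-p$ on $\Omega_Q$ and on $\Gamma_Q$ whenever $Q\subset K$ and $h_Q\le h_K/2$. The distribution $\Delta W$ is the sum of a function $F_0$ and a surface density $F_1$ on $\Sigma_0$, both supported in $K^+$. The product rule gives
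$$h_K\|F_0\|_\Omega+h_K^{1/2}\|F_1\|_{\Sigma_0}+h_K^{-1/2}\|W\|_\Gamma+h_K^{1/2}\|\nabla_\Gamma W\|_\Gamma\lesssim\beta_K .$$

For $\varphi\in C_c^\infty(\Omega)$, Hölder's inequality and the Sobolev embeddings of $H^{3/4}(\mathbb R^d)$ and of its trace space $H^{1/4}(\mathbb R^{d-1})$ give
$$h_K^{-3/4}\|\varphi\|_{K^+}+h_K^{-1/4}\|\varphi\|_{\Sigma_0\cap K^+}\lesssim\|\varphi\|_{H^{3/4}(\mathbb R^d)} .$$
Thus $\|\Delta W\|_{H^{-3/4}(\Omega)}\lesssim h_K^{-1/4}\beta_K$. Interpolation gives the same bound for $\|W\|_{H^{3/4}(\Gamma)}$. By (4) and Sobolev extension, we may extend $W$ so that
$$\|W\|_{H^{5/4}(\mathbb R^d)}\lesssim h_K^{-1/4}\beta_K .\tag{17}$$

**Small descendants.** Consider the active cells $Q$ obtained from $K$ by exactly $j$ bisections that satisfy $h_Q\le h_K/2$. With $t=2^{-j/d}$ we have $h_Q\simeq th_K$, and the balls $B_Q=B(x_Q,2h_Q)\supset U_Q$ have bounded overlap.

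Let $\pi_Q$ be the affine function that has the same mean and mean gradient as $W$ on $B_Q$. The fractional Poincaré inequality and the trace inequality give
$$\|W-\pi_Q\|_{1,Q}^2+h_Q^{-1}\|W-\pi_Q\|_{\Gamma_Q}^2\lesssim h_Q^{1/2}|\nabla W|_{H^{1/4}(B_Q)}^2 .$$
Also $h_Q\|\nabla\pi_Q\|_{\Gamma_Q}^2\lesssim\|\nabla W\|_{B_Q}^2$. Using $p+\pi_Q$ in the definition of $\rho_Q$, we obtain
$$\rho_Q^2\lesssim h_Q^{1/2}|\nabla W|_{H^{1/4}(B_Q)}^2+h_Q^2\|f+\Delta p\|_{\Omega_Q}^2+h_Q\|\nabla_\Gamma(g-p)\|_{\Gamma_Q}^2+1_{\{\Gamma_Q\ne\emptyset\}}\|\nabla W\|_{B_Q}^2 .$$

By (16) and (17), the first three terms sum over $Q$ to $\lesssim(t^{1/2}+t^2+t)\beta_K^2$. The balls in the last term lie in a boundary strip of volume $\lesssim th_K^d$. By Hölder's inequality and the Sobolev embedding of $H^{1/4}(\mathbb R^d)$, their contribution is
$$\lesssim(th_K^d)^{1/(2d)}\|W\|_{H^{5/4}(\mathbb R^d)}^2\lesssim t^{1/(2d)}\beta_K^2 .$$
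Summing over $j$ proves (15), and with it Proposition 4. ∎

## 6. Proof of Proposition 5

### 6.1 Three lemmas

**Lemma 8.** *Let $p=(p_K)$, where $p_K$ attains the minimum in $\rho_K$. Then*
$$\eta_K(p)+J_K^*(p)\lesssim\sum_{K'\sim K}\rho_{K'}.$$

*Proof.* The term $R_K(u-p_K)$, and the boundary term in $J_K^*$ when $g=0$, are at most $\rho_K$. For $\|p-p_K\|_{1,K}$, insert $u$ and use the triangle inequality.

Let $F=K\cap K'$ be a face meeting $\Omega$. If one of the two cells is cut, Lemma 6 gives $|p_K-p_{K'}|_K\lesssim\rho_K+\rho_{K'}$, which bounds both jumps.

If both cells are uncut, the trace inequality bounds $[p]=[p-u]$. For the normal derivative we use the usual bubble argument. Let $\varphi$ be the face bubble on $K\cup K'$ times the extension of $[\partial_np]$ that is constant in the normal direction. Then
$$\|[\partial_np]\|_F^2\lesssim\langle[\partial_np],\varphi\rangle_F=(f+\Delta p,\varphi)_\Omega-(\nabla(u-p),\nabla\varphi)_\Omega\lesssim h_K^{-1/2}(\rho_K+\rho_{K'})\|[\partial_np]\|_F .$$
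This proves the lemma. ∎

**Lemma 9.** *For $v\in\mathbb P(\mathcal T)$ there is $\varphi\in H_0^1(\Omega)$, extended by zero, with*
$$\|\nabla\varphi\|_\Omega^2+\sum_{K\in\mathcal T}h_K^{-2}\|v_K-\varphi\|_K^2\lesssim\|v\|_{\mathcal T}^2 .$$

*Proof.* Define a Lagrange finite element function $\varphi$ on $\widehat{\mathcal T}$. Give it the value zero at every node of a cell not contained in $\Omega$, and the average of the values of $v$ at every other node. On cells meeting $\Gamma$ we have $\varphi=0$, and the required bound is part of $\|v\|_{\mathcal T}$.

Let $K\subset\Omega$ and let $x$ be a node of $K$. All cells containing $x$ are active and are connected through faces. If they all lie in $\Omega$, the jumps across these faces bound $v_K(x)-\varphi(x)$. Otherwise follow a chain of them from $K$ to the first cell $K'$ that meets $\Gamma$. Every face crossed lies in $\Omega$, so the jumps and $\|v_{K'}\|_{K'}$ bound $v_K(x)$. Scaling, summation and an inverse estimate finish the proof. ∎

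Take compactly supported orthonormal tensor-product wavelets of class $C^2$ [Da]. For any $j_0$, the scaling functions of level $j_0$ and the wavelets of levels $j\ge j_0$ form an orthonormal basis $(\psi_\lambda)$ of $L^2(\mathbb R^d)$. Writing $h_\lambda=2^{-j}$ for the scale, one has
$$\sum_\lambda h_\lambda^{-2}|(y,\psi_\lambda)|^2\lesssim4^{j_0}\|y\|_{\mathbb R^d}^2+\|\nabla y\|_{\mathbb R^d}^2 .\tag{18}$$

Let $\Lambda$ index the wavelets and scaling functions of all levels whose supports lie in $\Omega$, and put $\phi_\lambda=h_\lambda\psi_\lambda$. Let $x_\lambda\in h_\lambda\mathbb Z^d$ be the translation point. The support of $\phi_\lambda$ has diameter $\simeq h_\lambda$ and lies within distance $\lesssim h_\lambda$ of $x_\lambda$. Moreover,
$$\|D^i\phi_\lambda\|_\infty\lesssim h_\lambda^{1-d/2-i}\qquad(i=0,1,2).$$

**Lemma 10.** *Every $\varphi\in H_0^1(\Omega)$ can be written as $\varphi=\sum_{\lambda\in\Lambda}c_\lambda\phi_\lambda$ in $L^2$, with $\|c\|_{\ell^2}\lesssim\|\nabla\varphi\|_\Omega$.*

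*Proof.* Take a Whitney partition of unity $(\vartheta_i)$ on $\Omega$. Let $r_i$ be the distance from $\operatorname{supp}\vartheta_i$ to $\Gamma$. Expand $\vartheta_i\varphi$ with starting scale $2^{-j_0}\simeq r_i$, chosen so small that every basis function involved is supported within distance $r_i/2$ of $\operatorname{supp}\vartheta_i$.

These basis functions belong to $\Lambda$, and each is used for boundedly many $i$. By (18) and Hardy's inequality, the summed coefficients satisfy
$$\|c\|_{\ell^2}^2\lesssim\sum_i\big(r_i^{-2}\|\vartheta_i\varphi\|_\Omega^2+\|\nabla(\vartheta_i\varphi)\|_\Omega^2\big)\lesssim\|\nabla\varphi\|_\Omega^2 .$$
The series may be rearranged because $c\mapsto\sum c_\lambda\phi_\lambda$ is bounded from $\ell^2$ to $L^2$. Indeed, $h_\lambda\lesssim1$, and the $\psi_\lambda$ of each level are orthonormal. ∎

### 6.2 An almost diagonal matrix

Fix the mesh $\mathcal T$. Call $\lambda\in\Lambda$ *fine* if $\operatorname{supp}\phi_\lambda\subset K^+$ for some $K\in\mathcal T$, and *coarse* otherwise. Then:

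* If $\lambda$ is fine, $h_\lambda\lesssim h$ on the support of $\phi_\lambda$.
* If $\lambda$ is coarse and its support meets $\omega_K$, then $h_K\lesssim h_\lambda$. Indeed, the support meets some $K'\sim K$ but is not contained in $K'^+$.

Let $X$ be the finite disjoint union of the coarse indices and the cells of $\mathcal T$. Each $i\in X$ has a position $x_i$ and a size $h_i$. Define the symmetric matrix
$$G_{ij}=\left(\frac{\min(h_i,h_j)}{\max(h_i,h_j)}\right)^{1+d/2}\quad\text{if }|x_i-x_j|\le A_0\max(h_i,h_j),\qquad G_{ij}=0\quad\text{otherwise}.$$
Choose the constant $A_0$ so large that the first case applies to wavelets with intersecting supports, to $(\lambda,K)$ when $\operatorname{supp}\phi_\lambda$ meets $\omega_K$, and to $(K,K')$ when $K'\in\mathcal N(K)$.

Let $G_M$ retain only the entries whose size ratio is at most $M$. In the $\ell^2$ operator norm,
$$\|G_M\|\le\|G\|\lesssim1,\qquad\|G-G_M\|\lesssim M^{-1}.\tag{19}$$
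To see this, fix $i$ and $k\ge0$. There are $\lesssim2^{kd}$ nonzero entries $G_{ij}$ with $h_j\simeq2^{-k}h_i$, and $\lesssim1$ with $h_j\simeq2^kh_i$. Each of these two groups contributes $\lesssim2^{-k}h_i^{d/2}$ to $\sum_jG_{ij}h_j^{d/2}$. Schur's test gives (19).

For nonnegative vectors on $X$, write $\mathbf x\preceq\mathbf y$ if $\mathbf x\le CG^n\mathbf y$ entrywise, with $C$ and $n$ independent of the mesh and the data. This relation is transitive, and it respects sums because $G_{ii}=1$. Vectors indexed by $\mathcal T$, such as $\boldsymbol\rho=(\rho_K)_{K\in\mathcal T}$, are extended by zero. Summation over $\mathcal N(K)$ is dominated by a constant times multiplication by $G$.

### 6.3 The discrete problem in multilevel coordinates

Let $\mathcal H$ be the Hilbert space of vectors $\xi=(\xi_i)_{i\in X}$ with $\xi_\lambda\in\mathbb R$ and $\xi_K\in\mathbb P_m$. Put
$$|\xi_K|=h_K^{-1}\|\xi_K\|_K,\qquad|\xi|=(|\xi_i|)_{i\in X},\qquad\|\xi\|^2=\sum_i|\xi_i|^2 .$$
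For a smooth function $\phi$, let $P\phi\in\mathbb P(\mathcal T)$ be the family of its affine Taylor polynomials at the points $x_K$. Define
$$\Phi\xi=\sum_{\lambda\text{ coarse}}\xi_\lambda\phi_\lambda,\qquad S\xi=\Pi\big(P\Phi\xi+(\xi_K)_K\big)\in V_{\mathcal T},\qquad H\xi=S\xi-\Phi\xi .$$

**Step 1: the remainder $H\xi$ is almost local.** If the support of a coarse $\phi_\lambda$ meets $\omega_K$, then $h_K^{1+d/2}\|D^2\phi_\lambda\|_\infty\lesssim G_{K\lambda}$. Taylor's theorem gives
$$|P\Phi\xi-\Phi\xi|_K+h_K\|\Delta\Phi\xi\|_{\Omega_K}\lesssim\sum_\lambda G_{K\lambda}|\xi_\lambda| .\tag{20}$$

Put $y=P\Phi\xi-\Phi\xi+(\xi_K)_K$, so that $(|y|_K)_K\preceq|\xi|$ and
$$H\xi=y+(\Pi-I)(\Phi\xi+y).$$
The seminorms $J_K^*$ vanish on $C_c^2(\Omega)$, so $J_K^*(\Phi\xi+y)=J_K^*(y)$. Now (H1) and (6) yield
$$(|H\xi|_K)_K\preceq|\xi| .\tag{21}$$

**Step 2: every $v\in V_{\mathcal T}$ equals $S\xi$ for some $\xi$ with $\|\xi\|\lesssim\|v\|_{\mathcal T}$.** Take $\varphi$ from Lemma 9 and its coefficients $c$ from Lemma 10. Set $\xi_\lambda=c_\lambda$ for coarse $\lambda$, and then $\xi_K=v_K-(P\Phi\xi)_K$. We get $S\xi=\Pi v=v$, and on $K$
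$$\xi_K=(v_K-\varphi)+(\varphi-\Phi\xi)+(\Phi\xi-P\Phi\xi).$$
Lemma 9 controls the first term, and (19) and (20) control the third.

The second term is $\sum_j\varphi_j$, where $\varphi_j$ collects the fine indices with $h_\lambda=2^{-j}$. Since $\varphi_j(x)=0$ unless $2^{-j}\lesssim h(x)$, Cauchy–Schwarz gives $|\sum_j\varphi_j|^2\lesssim h^2\sum_j4^j\varphi_j^2$. Hence
$$\|h^{-1}(\varphi-\Phi\xi)\|_\Omega^2\lesssim\sum_j4^j\|\varphi_j\|_\Omega^2\le\|c\|_{\ell^2}^2\lesssim\|v\|_{\mathcal T}^2 .$$

**Step 3: the stiffness operator.** Define the symmetric operator $\mathbf A$ on $\mathcal H$ by $(\mathbf A\xi,\xi')=a(S\xi,S\xi')$. Use (8), placing the Laplacian on the coarser function when there are two wavelets. For coarse $\lambda,\lambda'$ and any family $y$, this gives
$$|a(\phi_\lambda,\phi_{\lambda'})|\lesssim G_{\lambda\lambda'},\qquad|a(\phi_\lambda,y)|\lesssim\sum_KG_{\lambda K}|y|_K .$$
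Expand $S=\Phi+H$ in both arguments. With (6) and (21) we obtain $|(\mathbf A\xi,\xi')|\lesssim|\xi'|^{\top}G^n|\xi|$ for a fixed $n$. Taking $\xi'$ supported on a single index gives
$$|\mathbf A\xi|\preceq|\xi| .\tag{22}$$
In particular, $\|\mathbf A\|\le C_A$ for a constant $C_A$.

By (H2), $\mathbf A$ is positive semidefinite with kernel $\ker S$. A vector $\xi\perp\ker S$ has the smallest norm among all representatives of $S\xi$. So Step 2 and (H2) give
$$\|\xi\|^2\lesssim\|S\xi\|_{\mathcal T}^2\lesssim(\mathbf A\xi,\xi)\qquad(\xi\perp\ker S).\tag{23}$$
Thus $I-\mathbf A/C_A$ contracts $(\ker S)^\perp$ by a uniform factor $q_0<1$.

**Step 4: the right-hand side.** Let $p$ be as in Lemma 8 and put $z=\Pi p$. That lemma and (H1) give $(|z-p|_K)_K\preceq\boldsymbol\rho$. Together with (6), this gives
$$\big(\eta_K(z)+h_K^{-1}\|u-z\|_{K\cap\Omega}\big)_K\preceq\boldsymbol\rho .\tag{24}$$

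By the symmetry of $a$ and (8), for coarse $\lambda$,
$$|r_z(\phi_\lambda)|=|(u-z,\Delta\phi_\lambda)_\Omega|\lesssim\sum_KG_{\lambda K}\,h_K^{-1}\|u-z\|_{K\cap\Omega} .$$
Define $\mathbf r\in\mathcal H$ by $(\mathbf r,\xi)=r_z(S\xi)=r_z(\Phi\xi)+r_z(H\xi)$. The last estimate, together with (9), (21) and (24), gives
$$|\mathbf r|\preceq\boldsymbol\rho .\tag{25}$$

Write $u_{\mathcal T}-z=S\xi^*$ with $\xi^*\perp\ker S$. The discrete equation says that $\mathbf A\xi^*=\mathbf r$. By (23) and (25), $\|\xi^*\|\lesssim\rho(\mathcal T)$.

We have $u_{\mathcal T}=z+\Phi\xi^*+H\xi^*$. The function $\Phi\xi^*\in C_c^2(\Omega)$ enters the indicators only through its Laplacian. So (6), (20), (21) and (24) imply
$$(\eta_K(u_{\mathcal T}))_K\preceq\boldsymbol\rho+|\xi^*| .\tag{26}$$

**Step 5: iteration and truncation.** Set $\xi^0=0$ and $\xi^{k+1}=\xi^k+C_A^{-1}(\mathbf r-\mathbf A\xi^k)$. Step 3 gives
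$$\|\xi^*-\xi^k\|\lesssim q_0^k\,\rho(\mathcal T).$$
By (22), (25) and induction, $|\xi^k|\le C_kG^{n_k}\boldsymbol\rho$, with $C_k$ and $n_k$ independent of the mesh and the data.

Given $\delta>0$, insert $|\xi^*|\le|\xi^k|+|\xi^*-\xi^k|$ into (26), and choose $k$ large depending only on $\delta$. We obtain constants $C'$ and $n$, depending on $\delta$, and a nonnegative vector $\mathbf e$ such that
$$(\eta_K(u_{\mathcal T}))_K\le C'G^n\boldsymbol\rho+\mathbf e,\qquad\|\mathbf e\|_{\ell^2}\le\tfrac\delta2\,\rho(\mathcal T).$$
By (19), we can next choose $M\ge1$ with $C'\|G^n-G_M^n\|\le\delta/2$.

A nonzero entry of $G_M^n$ joins two indices by a chain of $n$ steps. Each step changes the size by a factor of at most $M$, and the position by at most $A_0$ times the larger size. Two cells joined by such a chain are therefore $L$-close, with $L$ depending only on $n$, $M$ and $A_0$. Taking the $\ell^2$ norm over $\mathcal A$ gives
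$$\eta_{\mathcal T}(\mathcal A)\le C'\|G\|^n\rho(\mathcal A^L)+\delta\,\rho(\mathcal T).$$
This proves Proposition 5 and completes the proof of Theorem 2. ∎
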